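\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\length}{Length}
\newcommand{\claim}[1]{\par\bigskip\noindent{\bf Claim #1:}}
\newcommand{\pf}{\par\smallskip\noindent{\bf Proof:}}
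\newcommand{\step}[2]{\par\bigskip\noindent{\bf Step #1: #2.}}

\begin{document}

\title[Affine space curves over an arbitrary field]{Curves in affine three-space are
set-theoretic complete intersections over every field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Cowsik and Nori says that affine curves in positive characteristic are
set-theoretic complete intersections. We prove that a curve in affine three-space over
any field $k$, with arbitrary singularities, is the zero set of two polynomials with
coefficients in $k$. The field need not be algebraically closed: it may be $\mathbb Q$,
$\mathbb R$ or a function field. The corresponding local statement holds in every
three-dimensional excellent regular local ring containing $\mathbb Q$. The proof is
algebraic. It deforms a reducible surface through the curve into a surface on which a
multiple of the curve is a principal divisor.
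\end{abstract}

\maketitle

\section{Introduction}

The problem of counting the equations of an algebraic set goes back to Kronecker, who
observed that $n+1$ equations always suffice in $n$-space, \cite{Kro82}. Storch,
\cite{Sto72}, and Eisenbud and Evans, \cite{EE73}, lowered the bound to $n$. For a curve
in $\bA^3$ this leaves a classical question: are two equations always enough? In other
words, is every affine space curve a set-theoretic complete intersection? We refer to
Lyubeznik's survey \cite{Lyu89} for the history of this question and of its local
version.

\smallskip
Ferrand and Szpiro gave a positive answer for local complete intersection curves,
\cite{Fer75}, \cite{Szp79}, and Mohan Kumar extended their result to $\bA^n$,
\cite{MK78}. Cowsik and Nori used the Frobenius map to remove all assumptions on the
singularities in positive characteristic, \cite{CN78}. In characteristic zero the answer
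is positive for monomial space curves and for certain determinantal curves, see
\cite{Bre79}, \cite{Val80}. To our knowledge the case of arbitrary singularities has
remained open, both in $k[x_1,x_2,x_3]$ and in $k[\![x_1,x_2,x_3]\!]$.

The heart of the matter is local. Since Gorenstein ideals of codimension two are complete
intersections, one has to construct a one-dimensional Gorenstein quotient of the power
series ring with a prescribed support. There is a second difficulty when $k$ is not
algebraically closed: two equations with coefficients in a finite extension of $k$ do not
yield two equations over $k$, because passing to their norms enlarges the zero set in
general.

\bigskip
In this paper we answer the question over every field. Our main results are the
following.

\medskip
\noindent{\bf Theorem A} (Theorem \ref{global}). {\it Let $k$ be any field and let
$I\subset k[x_1,x_2,x_3]$ be a radical ideal all of whose minimal primes have height two.
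Then $I=\sqrt{(f,g)}$ for some $f,g\in k[x_1,x_2,x_3]$.}

\medskip
\noindent{\bf Theorem B} (Theorem \ref{local}). {\it Let $S$ be a three-dimensional
regular local ring containing $\bQ$, with arbitrary residue field. Let $I$ be a radical
ideal of height two such that the completion of $S/I$ is reduced; this is automatic if $S$
is excellent. Then $I=\sqrt{(F,G)}$ for some $F,G\in S$.}

\medskip
Arbitrary residue fields are useful even if one only cares about complex varieties. For
instance, Theorem B implies that a subvariety of codimension two of a smooth variety is
locally the zero set of two functions, away from a closed set of codimension at least four
(Corollary \ref{codim4}).

\smallskip
We prove Theorem B by induction on the $\delta$-invariant. After one blow-up we may
assume that the curve supports a local complete intersection $Z$. Then $Z$ is a Cartier
divisor on a suitable surface $h_0=0$, but its class has no reason to be torsion. We add
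further surfaces $h_1=0,\dots,h_n=0$ and we pass to a small deformation
$F=h_0\cdots h_n-\varepsilon$ of the union. Definition \ref{admissible} lists conditions
which force the class of $Z$ to become torsion on the punctured surface $F=0$. One of them
asks for certain roots to exist in the residue fields of the nodes of the projectivized
tangent cone, and it is here that the arithmetic of $k$ enters. We meet it by choosing the
angles at which the components cross.

Some of the ingredients have well-known antecedents. Twisting by the components of a
reducible fibre is the basic device of limit linear series, \cite{EH86}, and the matching
of zeros, poles and leading coefficients at the nodes is analogous to the one for twisted
differentials, \cite{BCGGM18}. The control of the Picard group of a resolution by a finite
neighbourhood of the exceptional curve goes back to Artin, \cite{Art62}. The multiple
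structures that we produce are quasi-primitive in the sense of B\u{a}nic\u{a} and Forster,
\cite{BF86}. Theorem A is deduced from the local result by means of the theorem of Ferrand
and Szpiro, and its positive characteristic case is the theorem of Cowsik and Nori.

\smallskip
Section 2 contains the notation and an approximation result. In Section 3 we show that an
admissible system of plane curves produces two equations (Theorem \ref{gluing}), and in
Section 4 we construct such systems (Theorem \ref{existence}). Section 5 contains the
proofs of Theorems A and B, some consequences and examples.

\section{Quasi-primitive structures}

Unless otherwise stated, $k$ is an arbitrary field of characteristic zero. Let $(S,\n)$ be
a regular local ring of dimension three and let $I\subset S$ be a radical ideal of height
two. In order to pass from local to global equations we need to keep track of the generic
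shape of a complete intersection with radical $I$.

\begin{definition}
\label{qp}
We say that $(F,G)$ is a quasi-primitive pair of multiplicity $m$ for $I$ if
$\sqrt{(F,G)}=I$ and, for every minimal prime $\p$ of $I$,
$$
F\notin \p^2S_\p \qquad\text{and}\qquad \length\big(S_\p/(F,G)S_\p\big)=m .
$$
\end{definition}

In this case $S_\p/(F)$ is a discrete valuation ring. Hence $(F,G^e)$ is a quasi-primitive
pair of multiplicity $em$ for all $e\ge1$, and $(F,G)S_\p=FS_\p+\p^mS_\p$. Since $(F,G)$
is unmixed, we get
\begin{equation}
\label{sat}
(F,G)=\big((F)+I^m\big):\n^\infty .
\end{equation}
The next result shows that the right-hand side remains a complete intersection under small
perturbations of $F$, because its Artinian reduction does not change.

\begin{proposition}
\label{approx}
Assume that $I\widehat S$ is radical and has a quasi-primitive pair $(F,G)$ of
multiplicity $m$. There is an integer $s$ such that, for every $F'\in I$ with
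$F'-F\in\n^s\widehat S$, the ideal
$$
J=\big((F')+I^m\big):\n^\infty
$$
of $S$ is generated by two elements.
\end{proposition}

\begin{proof}
The formation of $J$ commutes with completion, so we may assume that $S$ is complete. Let
$t\in\n$ be a parameter of $S/I$. By \eqref{sat} there are $a\geq 0$ and $\alpha\in S$
with $t^aG\equiv\alpha F \pmod{I^m}$. Choose $s$ with $\n^s\subset(t^{a+1})+I^m$. Then
$F'\equiv F+t^{a+1}\beta\pmod{I^m}$ for some $\beta\in S$, and so
$$
\alpha F'\equiv t^a(G+t\alpha\beta)\pmod{I^m}.
$$
The ring $S/J$ is Cohen-Macaulay of dimension one and $t$ is regular on it. Hence
$G+t\alpha\beta\in J$, and $(F,G,t)\subset J+(t)$. On the other hand
$\length(S_\p/JS_\p)\ge m$ for every minimal prime $\p$ of $I$. The associativity formula
for multiplicities gives
$$
\length\big(S/(J+(t))\big)\ \ge\ m\sum_\p\length\big(S/(\p+(t))\big)
=\length\big(S/(F,G,t)\big).
$$
Therefore $J+(t)=(F,G,t)$, so $J/tJ\cong (J+(t))/(t)$ is generated by two elements. We
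conclude by Nakayama's lemma.
\end{proof}

\medskip
We now fix the notation for the next two sections. We put
$$
R=k[\![x,y,t]\!],\qquad \m=(x,y,t),\qquad A=k[\![t]\!].
$$
Let $X\to\Spec R$ be the blow-up of $\m$, with exceptional divisor $\bP^2_k$ and
$\cO_X(1)=\m\cO_X$. Recall that
\begin{equation}
\label{cohX}
H^0(X,\cO_X)=R,\qquad H^1(X,\cO_X(a))=0\quad\text{for all } a\in\mathbb Z.
\end{equation}
Let $U,V,T$ be the homogeneous coordinates of $\bP^2_A$, and let $\bA^2_A$ be the chart
with coordinates $u=U/T$, $v=V/T$. The sections $x,y,t$ of $\cO_X(1)$ define an
$A$-morphism $X\to\bP^2_A$. A form $h\in A[U,V,T]$ of degree $a$ pulls back to the element
$h(x,y,t)\in\m^a$, viewed as a section of $\cO_X(a)$. On $\bA^2_A$ we regard forms, and
meromorphic sections of $\cO(a)$, as functions by setting $T=1$.

The preimage of $\bA^2_A$ in $X$ is the spectrum of $R[u,v]$, where $u=x/t$, $v=y/t$, and
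$A[u,v]\to R[u,v]$ is an isomorphism modulo every power of $t$. So $X$ and $\bA^2_A$ have
the same complete local ring $\widehat\cO_P$ at a closed point $P\in\bA^2_k$. Moreover, a
closed subscheme of $\bA^2_A$ which is finite over $A$ can be viewed as a closed subscheme
of $X$, with the same ideal in each $\widehat\cO_P$.

\begin{definition}
\label{qpscheme}
A quasi-primitive scheme of multiplicity $m$ is a non-empty closed subscheme
$Z\subset\bA^2_A$, finite and flat over $A$, whose ideal in $\widehat\cO_P$ is generated
by a quasi-primitive pair of multiplicity $m$ at every closed point $P$ of $Z$. We denote
by $z$ the degree of $Z$ over $A$, and by $I(Z)\subset R$ the radical ideal of the image of
$Z$ in $\Spec R$.
\end{definition}

The minimal primes $\p$ of $I(Z)$ correspond to the generic points of $Z$, and $R_\p$ is
the local ring of $X$ at such a point. The local rings of $Z$ at its closed points are
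complete, so the ideal of a component of $Z$ through $P$ remains prime in $\widehat\cO_P$.
Hence regularity and length at the generic points of $Z$ can be computed equally well in
$\bA^2_A$, in $X$ or in $\widehat\cO_P$.

\section{Admissible systems of plane curves}

Let $Z$ be a quasi-primitive scheme. Let $h_0,\dots,h_n\in A[U,V,T]$ be forms of positive
degrees $d_0,\dots,d_n$ which are non-zero modulo $t$. We denote by $\cE_i\subset\bP^2_A$
the zero scheme of $h_i$ and by $E_i\subset\bP^2_k$ its special fibre, and we set
$$
d=d_0+\dots+d_n,\qquad r=3(z+d^2).
$$
A point lying on two of the curves $E_i$ will be called a \emph{node}, whether or not the
intersection is transversal. For a node $P\in E_i\cap E_j$ we write $\Sigma_P$ for the
connected component through $P$ of the scheme $\cE_i\cap\cE_j$.

\begin{definition}
\label{admissible}
The system $h_0,\dots,h_n$ is admissible for $Z$ if there are integers $N\ge1$ and
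$a_0,\dots,a_n\ge0$, an integer $c_P\ge1$ for each node $P$, and a meromorphic section
$g_i$ of $\cO_{\cE_i}(a_i)$ for each $i$, such that:
\begin{enumerate}
\item[(1)] $Z$ is an effective Cartier divisor on $\cE_0$, and $\cE_0$ is regular at the
generic points of $Z$. There are finitely many nodes, they lie in $\bA^2_k\setminus Z$,
and none of them lies on three of the curves.
\item[(2)] As Cartier divisors on $\cE_i$,
$$
\dv(g_i)=N_iZ+\sum_{j<i}\ \sum_{P\in E_i\cap E_j}c_P\Sigma_P
-\sum_{j>i}\ \sum_{P\in E_i\cap E_j}c_P\Sigma_P ,
$$
where $N_0=N$ and $N_i=0$ for $i>0$.
\item[(3)] If $P\in E_i\cap E_j$ and $i<j$, then $k_P=(a_i-a_j)/c_P$ is an integer and
$k_P\ge r$.
\item[(4)] If $P\in E_i\cap E_j$ and $i<j$, then
$$
\lambda_P=\frac{(g_ih_j^{c_P})(P)}{(g_jh_i^{-c_P})(P)}\in k(P)^*
$$
is a $c_P$-th power in the residue field $k(P)$.
\end{enumerate}
\end{definition}

By (1), each $\Sigma_P$ is a local subscheme of $\bA^2_A$, finite and flat over $A$, and it
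is a Cartier divisor on both curves through $P$. By (2), the functions $g_ih_j^{c_P}$ on
$\cE_i$ and $g_jh_i^{-c_P}$ on $\cE_j$ are units at $P$, so $\lambda_P$ is well defined.

\begin{theorem}
\label{gluing}
If a quasi-primitive scheme $Z$ has an admissible system, then $I(Z)$ has a
quasi-primitive pair in $R$.
\end{theorem}

\begin{proof}
Let $P\in E_i\cap E_j$ be a node, $i<j$. Near $P$ we write
$$
g_i=\alpha_P\,h_j^{-c_P}\ \text{ on }\cE_i,\qquad g_j=\beta_P\,h_i^{c_P}\ \text{ on }\cE_j,
$$
where $\alpha_P$ and $\beta_P$ are units. By (4) and Hensel's lemma there is a unit
$\xi_P\in\widehat\cO_P$ with
\begin{equation}
\label{match}
\alpha_P=\beta_P\,\xi_P^{c_P}\quad\text{on }\Sigma_P .
\end{equation}
The product $w_P=\prod_{l\ne i,j}h_l$ is a unit at $P$.

Let $\cI\subset A[u,v]$ be the ideal of the disjoint union of $Z$ and all the $\Sigma_P$.
Modulo $t$ it defines a local complete intersection of length $z+\sum_{i<j}d_id_j$ in the
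plane. Hence the finite $A$-algebra $A[u,v]/\cI^2$ has a special fibre of length
$3(z+\sum_{i<j}d_id_j)\le r$, and by Nakayama's lemma it is spanned over $A$ by the
monomials of degree at most $r$. So there is $e\in A[u,v]$ of degree at most $r$ such that
$$
e\in\cI_Z^2,\qquad
e\equiv t^{k_P-r}w_P\xi_P \pmod{(h_i,h_j)^2\widehat\cO_P}\quad
\text{for every node } P\in E_i\cap E_j .
$$
We define
$$
\varepsilon=t^{d+r}e(x/t,y/t)\in\m^{d+r},\qquad
F=\prod_{i=0}^nh_i(x,y,t)-\varepsilon .
$$
The series $F$ has order $d$. Let $Y\subset X$ be its strict transform, that is, the zero
scheme of $F$ as a section of $\cO_X(d)$. It is a Cohen-Macaulay surface, and $\m\cO_Y$
defines on it the Cartier divisor $E=E_0+\dots+E_n$, a plane curve of degree $d$. Let
$Y_r\subset Y$ be defined by $\m^r\cO_Y$. Notice that $Y_r$ does not depend on
$\varepsilon$.

\claim{1} $Z$ is a Cartier divisor on $Y$, and $Y$ is regular at the generic points of $Z$.
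At a node $P\in E_i\cap E_j$ there are $\tilde h_i,\tilde h_j,\tilde\xi\in\widehat\cO_P$,
congruent to $h_i,h_j,\xi_P$ modulo $t^r$, such that $Y$ has the equation
$$
\tilde h_i\tilde h_j=t^{k_P}\tilde\xi .
$$

\pf\ On the affine chart $Y$ is defined by $h_0\cdots h_n-t^re$. Along $Z$ this function
is congruent modulo $\cI_Z^2$ to a unit multiple of $h_0$, so the first assertion follows
from (1). At the node $P$ it has the form
$$
w_Ph_ih_j-(\eta_1h_i^2+\eta_2h_ih_j+\eta_3h_j^2)-t^{k_P}w_P\xi_P,
\qquad \eta_1,\eta_2,\eta_3\in t^r\widehat\cO_P .
$$
By Hensel's lemma the equation $w^2-(w_P-\eta_2)w+\eta_1\eta_3=0$ has a solution
$w\equiv w_P\pmod{t^r}$. Put
$$
\tilde h_i=h_i-\frac{\eta_3}{w}\,h_j,\qquad
\tilde h_j=h_j-\frac{\eta_1}{w}\,h_i,\qquad
\tilde\xi=\frac{w_P\,\xi_P}{w}.
$$
Then the function above equals $w(\tilde h_i\tilde h_j-t^{k_P}\tilde\xi)$.

\bigskip
Let $Y^\circ$ be the complement of the nodes in $Y$. It is covered by the open sets
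$W_i=Y\setminus\bigcup_{j\ne i}E_j$, any two of which meet in $Y\setminus E$. The ideals
$\m^{a_i}\cO_{W_i}$ therefore glue to an invertible ideal on $Y^\circ$. Let
$\cJ\subset\cO_Y$ be the ideal of the scheme-theoretic closure of the corresponding
divisor.

\claim{2} $\cJ$ is invertible. At a node $P\in E_i\cap E_j$, $i<j$, the ideal
$\cJ\widehat\cO_{Y,P}$ is generated by $\gamma_P=t^{a_j}\tilde h_i^{c_P}$.

\pf\ By Claim 1 the punctured spectrum of $\widehat\cO_{Y,P}$ is covered by the two open
sets $\tilde h_i\ne0$ and $\tilde h_j\ne0$, which map to $W_j$ and $W_i$ respectively. On
the first one $\gamma_P$ is a unit multiple of $t^{a_j}$. On the second one, since
$a_i=a_j+c_Pk_P$,
\begin{equation}
\label{gamma}
\gamma_P=t^{a_i}\,\tilde\xi^{c_P}\,\tilde h_j^{-c_P}.
\end{equation}
So $\gamma_P$ generates $\cJ$ on the punctured spectrum. It divides a power of $t$, hence
it is a non-zero divisor, and the ideal $(\gamma_P)$ of the two-dimensional Cohen-Macaulay
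ring $\widehat\cO_{Y,P}$ is unmixed. The claim follows because scheme-theoretic closure
commutes with flat base change.

\bigskip
Let $\cI_{Z/Y}$ be the ideal of $Z$ in $Y$. We consider the invertible ideal
$$
\cL=\cI_{Z/Y}^N\cdot\cJ\subset\cO_Y .
$$

\claim{3} The line bundle $\cL|_{Y_r}$ is trivial.

\pf\ The scheme $Y_r\cap Y^\circ$ is the disjoint union of the schemes $Y_r\cap W_i$, and
the morphism $X\to\bP^2_A$ maps $Y_r\cap W_i$ into $\cE_i$. On $Y_r\cap W_i$ the bundle
$\cL$ is the pull-back of $\cO_{\cE_i}(a_i)(-N_iZ)$. By (2) the pull-backs of
$g_0,\dots,g_n$ form a generator $\sigma$ of $\cL$ on $Y_r\cap Y^\circ$. We show that
$\sigma$ extends to a generator across each node $P\in E_i\cap E_j$, $i<j$. By faithful
flatness this can be checked over
$$
B=\widehat\cO_{Y_r,P}=\widehat\cO_P/(t^r,h_ih_j).
$$
The punctured spectrum of $B$ is the disjoint union of the open sets $h_i\ne0$ and
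$h_j\ne0$. By Claim 1 and \eqref{gamma}, in the free $B$-module generated by $\gamma_P$ we
have
\begin{align*}
\sigma&=\beta_Ph_i^{c_P}\cdot t^{a_j}=\beta_P\cdot\gamma_P
&&\text{on } h_i\ne0,\\
\sigma&=\alpha_Ph_j^{-c_P}\cdot t^{a_i}=\alpha_P\xi_P^{-c_P}\cdot\gamma_P
&&\text{on } h_j\ne0.
\end{align*}
Here $\beta_P$ is a unit of $B/(h_j)$ and $\alpha_P\xi_P^{-c_P}$ is a unit of $B/(h_i)$.
They have the same image in $B/(h_i,h_j)$ by \eqref{match}. Since $t^r,h_i,h_j$ is a
regular sequence, the sequence
$$
0\longrightarrow B\longrightarrow B/(h_i)\oplus B/(h_j)\longrightarrow B/(h_i,h_j)
\longrightarrow0
$$
is exact. Hence the two units come from a unit of $B$, as required.

\claim{4} The line bundle $\cL$ is trivial.

\pf\ By Claim 3 we have $\m^a\cL/\m^{a+1}\cL\cong\cO_E(a)$ for all $a\ge0$. As $E$ is a
plane curve of degree $d$, the group $H^1(E,\cO_E(a))$ vanishes for $a\ge d-2$, and in
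particular for $a\ge r$. The theorem on formal functions gives $H^1(Y,\m^r\cL)=0$. So the
generator of $\cL|_{Y_r}$ lifts to a global section of $\cL$. This section generates $\cL$
along $E$, hence everywhere, because $E$ contains all the closed points of $Y$.

\bigskip
By \eqref{cohX} the map $R\to H^0(Y,\cO_Y)$ is surjective, so the ideal $\cL$ is generated
by the image of an element $G\in R$. The blow-up identifies $Y\setminus E$ with the
punctured spectrum of $R/(F)$, and there $G$ cuts out the divisor $NZ$. Therefore
$\sqrt{(F,G)}=I(Z)$. If $Z$ has multiplicity $m$, then Claim 1 shows that $(F,G)$ is a
quasi-primitive pair of multiplicity $Nm$.
\end{proof}

\begin{remark}
The bound $r$ depends only on the degrees of $Z$ and of the curves. We shall use this to
fix all the integers of Definition \ref{admissible} before choosing the curves
$\cE_1,\dots,\cE_n$.
\end{remark}

\section{Construction of admissible systems}

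Our admissible system will consist of a general curve through $Z$, the graph of a
polynomial, and a number of conics. We begin with two lemmas, which together express
divisor classes on a graph as positive combinations of divisors of degree two. Points of
degree one would not be enough over a real field.

For a monic polynomial $Q\in A[u]$ we denote by $\pi_m(Q)\in A$ the sum of the $m$-th
powers of its roots. The proof of the first lemma uses finite differences, as in the
``easier'' Waring problem, \cite{Wri34}.

\begin{lemma}
\label{moments}
For every $M\ge1$ there is a finite list $(w_j)$ of pairwise distinct positive integers
with the following property. Let $p_1,\dots,p_M\in A$ and let $\Omega$ be a non-empty open
subset of the affine plane of monic quadratic polynomials over $k$. Then there are monic
quadratic polynomials $Q_j\in A[u]$ such that
$$
\sum_jw_j\,\pi_m(Q_j)=p_m\qquad\text{for } m=1,\dots,M,
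$$
and whose reductions modulo $t$ are separable, pairwise coprime and belong to $\Omega$.
\end{lemma}

\begin{proof}
For $\alpha\in\bQ(\sqrt{-1})$ put
$\tau(\alpha)=(\alpha^m+\bar\alpha^m)_{1\le m\le M}\in\bQ^M$. The composition of $\tau$
with a non-zero real linear form is a non-constant harmonic polynomial, invariant under
conjugation and vanishing at $0$. So it takes both signs on open subsets of the upper
half-plane. Hence the vectors $\tau(\alpha)$, with $\alpha$ in the upper half-plane and
outside any given finite set, lie in no closed half-space bounded by a hyperplane through
$0$, and finitely many of them generate $\bQ^M$ as a cone. Let $\Lambda$ be the union of
three disjoint finite sets of such elements $\alpha$, each with the latter property. For
every integer $\eta$ the system
\begin{equation}
\label{weights}
\sum_{\alpha\in\Lambda}w_\alpha\,\tau(\alpha)=(\eta,\dots,\eta)
\end{equation}
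has solutions in strictly positive rational numbers. Any two of the coordinates $w_\alpha$
of a solution can be perturbed independently, since the remaining vectors span $\bQ^M$.

A \emph{block} consists of variables $y_0,\dots,y_M$ and, for $1\le i\le M$, $0\le a<i$ and
$\alpha\in\Lambda$, of the quadratic polynomial $Q_{ia\alpha}\in\bQ[y_0,\dots,y_M][u]$ with
roots
$$
y_0+\alpha(y_i+a-y_0),\qquad y_0+\bar\alpha(y_i+a-y_0),
$$
together with a weight $w_{ia\alpha}$. We require $(w_{ia\alpha})_\alpha$ to be a positive
solution of \eqref{weights} with $\eta=\eta_{ia}=(-1)^{i-1-a}\binom{i-1}{a}$. By the
binomial theorem, for $1\le m\le M$,
$$
\sum_\alpha w_{ia\alpha}\,\pi_m(Q_{ia\alpha})
=\eta_{ia}(y_i+a)^m+\Big(2\sum_\alpha w_{ia\alpha}-\eta_{ia}\Big)y_0^m .
$$
Now $\sum_a\eta_{ia}(y_i+a)^m$ is the $(i-1)$-st finite difference of $y_i^m$. It is
constant if $i>m$, and it equals $m!\,y_m$ plus a constant if $i=m$. Thus
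\begin{equation}
\label{triangular}
\sum_{i,a,\alpha}w_{ia\alpha}\,\pi_m(Q_{ia\alpha})
=m!\,y_m+(\text{a polynomial in } y_0,\dots,y_{m-1}).
\end{equation}
The roots occurring in a block are pairwise distinct affine functions of the variables,
and each $Q_{ia\alpha}$ defines a dominant map to the plane of monic quadratic polynomials.

We take three blocks with independent variables, and we choose all their weights pairwise
distinct. Let $(Q_j)$ and $(w_j)$ be the resulting lists. Since the $p_m$ are arbitrary,
it is enough to prove the assertion for these rational weights and then to clear
denominators.

Consider the equations of the statement modulo $t$. By \eqref{triangular} they express the
variables $y_1,\dots,y_M$ of any one block as polynomials in all the other variables. So
the solutions form an affine space over $k$, which projects onto the space of the variables
of any two blocks. Each of the conditions imposed on the reductions is a non-empty open
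condition involving at most two blocks. As $k$ is infinite, there is a solution over $k$
satisfying all of them.

At this solution the map $(Q_j)_j\mapsto(\sum_jw_j\pi_m(Q_j))_m$, defined on all tuples of
monic quadratic polynomials, is smooth. Indeed, the roots $\theta$ are \'etale coordinates,
they are distinct and at least $M$ in number, and so the Jacobian matrix
$(m\,w_j\theta^{m-1})$ has rank $M$. By Hensel's lemma the solution lifts to $A$.
\end{proof}

\begin{lemma}
\label{graph}
Let $f\in A[u]$ be monic of degree $\delta\ge2$, and let $\cE\subset\bP^2_A$ be defined by
the homogenization of $v-f(u)$. Let $\psi=\prod_lf_l^{b_l}$, with $f_l\in A[u]$ monic and
$b_l\in\mathbb Z$. Assume that for some integer $e$
$$
\sum_lb_l\deg f_l=e\delta,\qquad
\sum_lb_l\,\pi_m(f_l)=e\,\pi_m(f)\quad\text{for } m=1,\dots,\delta^2 .
$$
Then the meromorphic section $\psi\,T^e$ of $\cO_\cE(e)$ has divisor $\sum_lb_l\,V(f_l)$,
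where $V(f_l)$ is the divisor $f_l(u)=0$ of $\cE\cap\bA^2_A\cong\Spec A[u]$.
\end{lemma}

\begin{proof}
The scheme $\cE$ is integral and its only closed point at infinity is $(0:1:0)$. Let $\cO$
be its local ring at this point. Since $\psi\,T^e=(\psi/f^e)V^e$, we have to show that
$\psi/f^e$ is a unit of $\cO$.

Put $s=1/u$. The local coordinates $\zeta=U/V=u/f$ and $\omega=T/V=1/f$ expand in
$A[\![s]\!]$ with leading terms $s^{\delta-1}$ and $s^\delta$. By the Weierstrass division
theorem $\widehat\cO$ is a free $A[\![\omega]\!]$-module with basis
$1,\zeta,\dots,\zeta^{\delta-1}$. The integers $a(\delta-1)+b\delta$, with $0\le a<\delta$
and $b\ge0$, are distinct and include all the integers $\ge\delta^2$. Hence $\widehat\cO$
is a subring of $A[\![s]\!]$ containing $s^{\delta^2}A[\![s]\!]$.

For a monic polynomial $Q$ one has $\log(Q/u^{\deg Q})=-\sum_{m\ge1}\pi_m(Q)s^m/m$. So the
hypothesis gives $\psi/f^e\in1+s^{\delta^2}A[\![s]\!]$. This element of the fraction field
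of $\cO$ is a unit of $\widehat\cO$, hence a unit of $\cO$ by faithful flatness.
\end{proof}

\begin{theorem}
\label{existence}
Every quasi-primitive scheme $Z\subset\bA^2_A$ has an admissible system.
\end{theorem}

\begin{proof}
Fix a $k$-rational point of $\bA^2_k\setminus Z$. We denote by $o$ both this point and the
corresponding constant section of $\bA^2_A$. We are going to construct curves
$\cE_0,\dots,\cE_n$ satisfying condition (1), and subschemes
$$
D\sqcup o\subset\cE_0\cap\cE_1,\qquad D_j\subset\cE_1\cap\cE_j\quad(j=2,\dots,n),
$$
finite and \'etale over $A$, along which the intersections are transversal. We shall also
construct meromorphic sections $\phi_i$ of $\cO_{\cE_i}(e_i)$ such that
\begin{equation}
\label{phi}
\begin{aligned}
\dv(\phi_0)&=NZ-2D-b\,o,\\
\dv(\phi_1)&=2D+b\,o-\textstyle\sum_{j\ge2}e_jD_j,\\
\dv(\phi_j)&=e_jD_j\qquad(j\ge2),
\end{aligned}
\end{equation}
for suitable positive integers $N,b,e_0,\dots,e_n$. Given these data, we set
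$$
g_i=\phi_i\,\prod_{l<i}h_l\,\prod_{l>i}h_l^{-1},\qquad
a_i=e_i+\sum_{l<i}d_l-\sum_{l>i}d_l .
$$
Then condition (2) holds with
$$
c_P=\begin{cases}
3&\text{if } P\in D,\\
b+1&\text{if } P=o,\\
e_j+1&\text{if } P\in D_j,\\
1&\text{at all the other nodes.}
\end{cases}
$$
Condition (4) is empty when $c_P=1$. For a node $P\in E_i\cap E_j$ with $i<j$ and
$c_P=c+1$, the definition of $g_i$ and $g_j$ gives
\begin{equation}
\label{lambda}
\lambda_P=(\phi_ih_j^{c})(P)\cdot(h_i^{c}/\phi_j)(P)\cdot\prod_{i<l<j}h_l(P)^{-2},
\end{equation}
where the first factor is computed on $E_i$ and the second one on $E_j$.

\step{1}{The curve $\cE_0$}
Let $\cI$ be the ideal sheaf of $Z\sqcup o$ in $\bP^2_A$. Choose a multiple $d_0$ of $3z$
so large that $\cI(d_0-1)$ is globally generated and $H^1(\cI(d_0))=0$. The forms of degree
$d_0$ over $k$ vanishing on the special fibre of $Z\sqcup o$ define an embedding of the
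complement of this finite set. By Bertini's theorem a general such form defines a
geometrically integral curve $E_0$. It is also a minimal generator of the ideal of the
special fibre at each of its points; in particular $E_0$ is smooth at $o$.

We lift this form to a section $h_0$ of $\cI(d_0)$. Then $Z$ and $o$ are Cartier divisors
on $\cE_0$. The sections which are singular at a given generic point of $Z$ lie in a proper
subspace of $H^0(\cI(d_0))\otimes_Ak(\!(t)\!)$, because $\cI(d_0)$ is globally generated
and $Z$ is quasi-primitive. So, after adding to $h_0$ a suitable element of
$tH^0(\cI(d_0))$, we may assume that $\cE_0$ is regular at the generic points of $Z$.

\step{2}{The integers}
Put $\nu=d_0^2$ and $d_1=2\nu+4$. Let $w_2>\dots>w_n$ be the integers given by Lemma
\ref{moments} for $M=d_1^2$, and put $d_2=\dots=d_n=2$. The numbers $n$, $d$, $r$ and the
differences $a_i-e_i$ are now fixed, and $|a_i-e_i|<d$.

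Choose $w\ge r+2d$ divisible by $6z$ and by all the differences $w_j-w_l$, $j\ne l$, and
set $e_j=ww_j$ for $j\ge2$. Then $a_n\ge0$, and $a_j-a_l\ge r$ for $2\le j<l$. The integers
$e_2+1,\dots,e_n+1$ are prime to $3z$. They are also pairwise coprime, because a common
prime factor of two of them would divide $w(w_j-w_l)$, hence $w$. By the Chinese remainder
theorem we can choose a multiple $e_1$ of $3z$ such that
$$
e_j+1\ \text{ divides }\ a_1-a_j\qquad\text{for all } j\ge2.
$$
We take $e_1$ so large that all the quotients are at least $r$ and that
$$
b=d_1e_1+2\sum_{j\ge2}e_j-2\nu
$$
is positive. Notice that $6z$ divides $b$. Since $3(b+1)$ is odd, there is an even integer
$e_0>0$ such that $a_0-a_1$ is a multiple of $3(b+1)$ and is at least $3(b+1)r$. Finally,
we put
$$
N=(d_0e_0+2\nu+b)/z ,
$$
which is an even integer. With these choices condition (3) holds.

\step{3}{The divisor $D$}
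The line bundle
$$
\mathcal M=\cO_{\cE_0}\Big(\frac N2\,Z-\frac b2\,o\Big)\otimes\cO_{\cE_0}(-e_0/2)
$$
has degree $\nu\ge2p_a(E_0)$ on the geometrically integral curve $E_0$. Hence
$\mathcal M|_{E_0}$ is globally generated and its first cohomology group vanishes. By
Bertini's theorem the zero scheme of a general section is reduced, lies in the smooth locus
of $E_0$, and avoids $Z$, $o$ and the line at infinity. This section lifts to $\cE_0$. The
zero scheme $D\subset\bA^2_A$ of a lift is finite and \'etale of degree $\nu$ over $A$, and
there is a meromorphic section $\phi_0$ of $\cO_{\cE_0}(e_0)$ as in \eqref{phi}.

After a general $k$-linear change of the coordinates $U,V$ we may assume that
$(0:1:0)\notin E_0$, that $u$ separates the geometric points of the special fibre of
$Z\sqcup D\sqcup o$, and that $\partial_vh_0$ does not vanish at the closed points of
$D\sqcup o$. Then $u$ identifies $D$ with $\Spec A[u]/(Q)$, where $Q$ is monic of degree
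$\nu$. We write $u_o\in k$ for the value of $u$ at $o$, and
$\sigma_P=-(\partial_uh_0/\partial_vh_0)(P)$ for the slope of $E_0$ at a closed point $P$
of $D\sqcup o$. At a closed point $P$ of $D$ the polynomial $Q$ is a local equation of $D$
on $\cE_0$, so we can define
$$
\mu_P=(\phi_0Q^2)(P)\cdot\frac{\partial_vh_0(P)^2}{Q'(P)^4}\in k(P)^* .
$$

\step{4}{The graph $\cE_1$}
The polynomial $(u-u_o)Q$ has unit discriminant. By Hermite interpolation there is
$f_0\in A[u]$ of degree less than $2\nu+2$ whose graph contains $D\sqcup o$ and such that
$$
f_0'(P)=\sigma_P+\mu_P^{-1}\ \text{ for all closed points } P\in D,\qquad
f_0'(o)\ne\sigma_o\ \text{ in } k.
$$
The same conditions hold for the monic polynomial of degree $d_1$
$$
f=f_0+(u^2+\rho)(u-u_o)^2Q^2,\qquad\rho\in k,
$$
and we choose $\rho$ so that the graph of $f$ does not meet $Z$. Let $h_1$ be the
homogenization of $v-f(u)$. The curve $E_1$ is integral and its only point at infinity is
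$(0:1:0)$. So $E_0\cap E_1$ is a finite subset of $\bA^2_k\setminus Z$, and the
intersection is transversal along $D\sqcup o$.

\step{5}{The divisors $D_j$}
Let $\Omega$ be the open set of monic quadratic polynomials $q$ over $k$ which do not
vanish at any point of $E_0\cap E_1$ and are prime to the quotient of the division of
$f\bmod t$ by $q$. It is non-empty, because for $q=(u-\theta)^2$ this quotient takes the
value $f''(\theta)/2$ at $\theta$. By Lemma \ref{moments} there are monic quadratic
polynomials $Q_2,\dots,Q_n\in A[u]$, whose reductions are separable, pairwise coprime and
belong to $\Omega$, such that
$$
w\sum_{j\ge2}w_j\,\pi_m(Q_j)=2\pi_m(Q)+b\,u_o^m-e_1\pi_m(f)\qquad
\text{for } m=1,\dots,d_1^2 .
$$
Let $D_j\subset\cE_1\cap\bA^2_A$ be the divisor $Q_j(u)=0$. These divisors are \'etale over
$A$, pairwise disjoint and disjoint from $\cE_0$. By Lemma \ref{graph} and the definition
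of $b$, for every $\kappa\in k^*$ the section
$$
\phi_1=\kappa\,Q^2\,(u-u_o)^b\prod_{j\ge2}Q_j^{-e_j}\cdot T^{e_1}
$$
has the divisor prescribed in \eqref{phi}.

We now arrange condition (4) along $D\sqcup o$. By \eqref{lambda} it does not involve
$h_2,\dots,h_n$. At $o$ we have $\lambda_o=\mu_o/\kappa$, where $\mu_o\in k^*$ does not
depend on $\kappa$. We take $\kappa=\mu_o^{-b}$, so that $\lambda_o=\mu_o^{b+1}$.

Let $P$ be a closed point of $D$ and put $\Delta=f'(P)-\sigma_P=\mu_P^{-1}$. Using $u$ as a
local coordinate on both curves, we see that $h_1/Q$ takes the value $-\Delta/Q'(P)$ on
$E_0$, and that $h_0/Q$ takes the value $\partial_vh_0(P)\Delta/Q'(P)$ on $E_1$. Hence
\eqref{lambda}, with $c=2$, becomes
$$
\lambda_P=\mu_P\,\Delta^4\cdot(Q^2/\phi_1)(P)
=\mu_P^{-3}\,\mu_o^{b}\,(u(P)-u_o)^{-b}\prod_{j\ge2}Q_j(P)^{e_j}.
$$
This is a cube, because $3$ divides $b,e_2,\dots,e_n$.

\step{6}{The conics $\cE_2,\dots,\cE_n$}
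We construct them in increasing order of the index. Fix $j\ge2$ and divide:
$f=S_jQ_j+B_j$ with $\deg B_j\le1$. Put $L_j=v-B_j(u)$. Then $D_j$ is defined by
$Q_j=L_j=0$, the functions $Q_j,L_j$ are local parameters of $\bA^2_k$ at the closed points
of $D_j$, and
$$
h_1=L_j-S_jQ_j .
$$
Let $h_j$ be the quadratic form with affine equation
$$
h_j=Q_j+\Gamma_j(u)\,L_j+\rho_jL_j^2,
$$
where $\Gamma_j\in k[u]$, of degree at most one, and $\rho_j\in k$ are to be chosen. The
line $L_j=0$ cuts out $D_j$ on $\cE_j$, so $\phi_j=L_j^{e_j}$ satisfies \eqref{phi}.

Let $P$ be a closed point of $D_j$ and put $\Delta_P=1+\Gamma_j(P)S_j(P)$. The curves $E_1$
and $E_j$ are transversal at $P$ exactly when $\Delta_P\ne0$. The function $h_j/Q_j$ on
$E_1$ and the function $h_1/L_j$ on $E_j$ both take the value $\Delta_P$ at $P$. So
\eqref{lambda} becomes
$$
\lambda_P=\mu_P\,\Delta_P^{2e_j},\qquad\text{where}\quad
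\mu_P=(\phi_1Q_j^{e_j})(P)\prod_{1<l<j}h_l(P)^{-2}\in k(P)^* .
$$
Here $\mu_P$ depends only on earlier choices; the conics already constructed avoid $D_j$,
as we ensure below. We have $S_j(P)\ne0$ by the definition of $\Omega$, and a polynomial of
degree at most one can take arbitrary values at the closed points of $D_j$. Since $e_j$ is
even, we can therefore choose $\Gamma_j$ with $\Delta_P=\mu_P^{-e_j/2}$ for all these
points. Then
$$
\lambda_P=\mu_P^{1-e_j^2}=\big(\mu_P^{1-e_j}\big)^{e_j+1},
$$
and condition (4) holds along $D_j$.

It remains to choose $\rho_j$. Consider the finite set formed by the closed points of $Z$
and of the $D_l$ with $l\ne j$, the nodes of $E_0,\dots,E_{j-1}$, and the points at
infinity of these curves. It is disjoint from $D_j$. The forms $Q_j$ and $L_j$ have no
common zero outside $D_j$, so at each point of this set $h_j$ vanishes for at most one value
of $\rho_j$. We choose $\rho_j$ so that $E_j$ avoids the set. In particular $E_j$ has no
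component in common with $E_0,\dots,E_{j-1}$, and it meets them only in $\bA^2_k$.

\medskip
When all the conics have been chosen, conditions (1)--(4) hold.
\end{proof}

\section{Main results and examples}

We can now prove Theorem B, in a more precise form.

\begin{theorem}
\label{local}
Let $S$ be a three-dimensional regular local ring containing $\bQ$, and let $I\subset S$ be
a radical ideal of height two.

\noindent
(i) If $S$ is complete, then $I$ has a quasi-primitive pair.

\noindent
(ii) If the completion of $S/I$ is reduced, then $I$ is the radical of an ideal generated
by two elements.
\end{theorem}

\begin{proof}
$(i)$ By Cohen's theorem $S=R=k[\![x,y,t]\!]$. Let $B=R/I$, let $\overline B$ be its
normalization, and put $\delta(B)=\length_B(\overline B/B)$, which is finite. We use
induction on $\delta(B)$, for all fields $k$ of characteristic zero at once. If
$\delta(B)=0$, then $B$ is regular and two generators of $I$ form a quasi-primitive pair of
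multiplicity one.

Assume $\delta(B)>0$. After a general linear change of coordinates, $t$ generates
$\m\overline B$. Then $B$ is finite over $A$, and $B'=B[x/t,y/t]\subset\overline B$ is a
reduced quotient of $A[u,v]$, finite and flat over $A$. We have $B'\ne B$, since otherwise
$\m B=tB$. The ring $B'$ is the product of its localizations $B'_P$ at the maximal ideals,
so $\delta(B'_P)<\delta(B)$ for each $P$. Moreover $B'_P$ is a quotient of $\widehat\cO_P$,
which is a complete regular local ring of dimension three.

By induction the kernel of $\widehat\cO_P\to B'_P$ has a quasi-primitive pair $(F_P,G_P)$.
Replacing the $G_P$ by suitable powers, we may assume that all these pairs have the same
multiplicity. The ring $\prod_P\widehat\cO_P/(F_P,G_P)$ is finite and flat over $A$, and it
is a quotient of $A[u,v]$ by Nakayama's lemma. So it defines a quasi-primitive scheme $Z$,
and $I(Z)=I$. We conclude by Theorems \ref{existence} and \ref{gluing}.

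\noindent
$(ii)$ Since $I$ is dense in $I\widehat S$, this follows from $(i)$ and Proposition
\ref{approx}.
\end{proof}

For the global statement we use the following two known results.

\begin{theorem}
\label{known}
Let $k$ be any field and let $J\subset k[x_1,x_2,x_3]$ be an ideal all of whose minimal
primes have height two. Then $\sqrt J$ is the radical of an ideal generated by two elements
in each of the following cases:

\noindent
(i) $J$ is locally generated by two elements {\rm(\cite{Fer75}, \cite{Szp79}; see also
\cite{MK78})};

\noindent
(ii) $k$ has positive characteristic {\rm(\cite{CN78})}.
\end{theorem}

In (ii) it is enough to know the result for perfect fields, since equations over the
perfect closure of $k$ have powers with coefficients in $k$.

\begin{theorem}
\label{global}
Let $k$ be any field and let $I\subset k[x_1,x_2,x_3]$ be a radical ideal all of whose
minimal primes have height two. Then there are $f,g\in k[x_1,x_2,x_3]$ with
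$I=\sqrt{(f,g)}$.
\end{theorem}

\begin{proof}
By Theorem \ref{known} (ii) we may assume that $k$ has characteristic zero. Let $C$ be the
curve defined by $I$, and let $\n_1,\dots,\n_q$ be the maximal ideals of its singular
points. The completion of $I$ at $\n_i$ is radical, so by Theorem \ref{local} it has a
quasi-primitive pair $(F_i,G_i)$. We may assume that all these pairs have the same
multiplicity $m$. Let $s$ be an integer for which Proposition \ref{approx} holds at every
$\n_i$. By the Chinese remainder theorem there is $F\in I$ which is congruent to $F_i$
modulo $\n_i^s$ for all $i$.

We are free to add to $F$ any $k$-linear combination of a finite set of generators of
$I\,\n_1^s\cdots\n_q^s$. On the regular locus of $C$ these elements generate $I/I^2$, which
is a vector bundle of rank two on a curve. By a dimension count, for a general combination
the class of $F$ in $I/I^2$ does not vanish at any regular point of $C$.

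Let $J$ be the intersection of the minimal primary components of $(F)+I^m$; then
$\sqrt J=I$. At a regular point of $C$ we can write $I=(F,H)$ locally, and so $J=(F,H^m)$.
At a singular point $J$ is generated by two elements by Proposition \ref{approx}. The result
follows from Theorem \ref{known} (i).
\end{proof}

\begin{corollary}
Over any field, every closed subset of $\bA^3$ without isolated points is the zero set of
two polynomials.
\end{corollary}

\begin{proof}
A proper closed subset of this kind is the union of a surface $V(h)$ and a curve $V(f,g)$,
either of which may be empty. This union is $V(hf,hg)$.
\end{proof}

The next consequence requires residue fields which are not algebraically closed, even when
the ground field is $\mathbb C$.

\begin{corollary}
\label{codim4}
Let $W$ be a smooth variety over a field of characteristic zero and let $C\subset W$ be a
closed subset of pure codimension two. There is a closed subset of codimension at least
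four in $W$ outside which $C$ is, locally in the Zariski topology, the zero set of two
regular functions.
\end{corollary}

\begin{proof}
The points of $W$ near which $C$ is the zero set of two functions form an open set. It
contains $W\setminus C$ and the generic points of $C$. By Theorem \ref{local} (ii) it also
contains every point $\xi\in C$ with $\dim\cO_{W,\xi}=3$.
\end{proof}

\begin{example}
The bound in Corollary \ref{codim4} is sharp. By Hartshorne's connectedness theorem,
\cite{Har62}, the union of two planes of $\bA^4$ which meet only at the origin is not the
zero set of two functions near the origin.
\end{example}

\begin{example}
For $k$ of characteristic zero, Moh constructed primes of height two in $k[\![x,y,t]\!]$
with an arbitrarily large minimal number of generators, \cite{Moh74}. By Theorem
\ref{local} each of them is the radical of an ideal generated by two elements.
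\end{example}

\begin{example}
Let $K$ be a number field and let $\varphi_1,\varphi_2,\varphi_3\in K[s]$ be polynomials,
not all constant. By Theorem \ref{global} the kernel of the map
$$
\bQ[x_1,x_2,x_3]\longrightarrow K[s],\qquad x_i\longmapsto\varphi_i,
$$
is the radical of an ideal generated by two polynomials with rational coefficients. In
general no branch of this curve is defined over $\bQ$.
\end{example}

\begin{remark}
The equations given by our proof have very large order. The series
$F=h_0\cdots h_n-\varepsilon$ of Theorem \ref{gluing} is not homogeneous, even when the
ideal is. In particular we make no claim about homogeneous equations, or about the
corresponding problem for connected curves in $\bP^3$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Art62}
M.~Artin, \emph{Some numerical criteria for contractability of curves on algebraic
surfaces}, Amer. J. Math. \textbf{84} (1962), 485--496.

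\bibitem{BCGGM18}
M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky, and M.~M\"oller,
\emph{Compactification of strata of Abelian differentials}, Duke Math. J. \textbf{167}
(2018), 2347--2416.

\bibitem{BF86}
C.~B\u{a}nic\u{a} and O.~Forster, \emph{Multiplicity structures on space curves}, The
Lefschetz centennial conference, Part I, Contemp. Math., vol.~58, Amer. Math. Soc., 1986,
pp.~47--64.

\bibitem{Bre79}
H.~Bresinsky, \emph{Monomial space curves in $\mathbb A^3$ as set-theoretic complete
intersections}, Proc. Amer. Math. Soc. \textbf{75} (1979), 23--24.

\bibitem{CN78}
R.~C. Cowsik and M.~V. Nori, \emph{Affine curves in characteristic $p$ are set theoretic
complete intersections}, Invent. Math. \textbf{45} (1978), 111--114.

\bibitem{EE73}
D.~Eisenbud and E.~G. Evans, \emph{Every algebraic set in $n$-space is the intersection of
$n$ hypersurfaces}, Invent. Math. \textbf{19} (1973), 107--112.

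\bibitem{EH86}
D.~Eisenbud and J.~Harris, \emph{Limit linear series: basic theory}, Invent. Math.
\textbf{85} (1986), 337--371.

\bibitem{Fer75}
D.~Ferrand, \emph{Courbes gauches et fibr\'es de rang $2$}, C. R. Acad. Sci. Paris S\'er. A
\textbf{281} (1975), 345--347.

\bibitem{Har62}
R.~Hartshorne, \emph{Complete intersections and connectedness}, Amer. J. Math. \textbf{84}
(1962), 497--508.

\bibitem{Kro82}
L.~Kronecker, \emph{Grundz\"uge einer arithmetischen Theorie der algebraischen Gr\"ossen},
J. Reine Angew. Math. \textbf{92} (1882), 1--122.

\bibitem{Lyu89}
G.~Lyubeznik, \emph{A survey of problems and results on the number of defining equations},
Commutative algebra (Berkeley, CA, 1987), Math. Sci. Res. Inst. Publ., vol.~15, Springer,
1989, pp.~375--390.

\bibitem{Moh74}
T.~T. Moh, \emph{On the unboundedness of generators of prime ideals in powerseries rings of
three variables}, J. Math. Soc. Japan \textbf{26} (1974), 722--734.

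\bibitem{MK78}
N.~Mohan Kumar, \emph{On two conjectures about polynomial rings}, Invent. Math.
\textbf{46} (1978), 225--236.

\bibitem{Sto72}
U.~Storch, \emph{Bemerkung zu einem Satz von M. Kneser}, Arch. Math. (Basel) \textbf{23}
(1972), 403--404.

\bibitem{Szp79}
L.~Szpiro, \emph{Lectures on equations defining space curves}, Tata Institute of
Fundamental Research, Bombay; Springer, 1979.

\bibitem{Val80}
G.~Valla, \emph{On determinantal ideals which are set-theoretic complete intersections},
Compositio Math. \textbf{42} (1980/81), 3--11.

\bibitem{Wri34}
E.~M. Wright, \emph{An easier Waring's problem}, J. London Math. Soc. \textbf{9} (1934),
267--272.

\end{thebibliography}

\end{document}
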